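# The non-abelian Hodge correspondence for all weakly normal compact Kähler spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every weakly normal compact Kähler space, in particular on every normal one, local systems are equivalent to semistable Higgs bundles with vanishing Chern numbers. The equivalence commutes with pull-back by arbitrary holomorphic maps. This removes the klt hypothesis from the correspondences of Greb–Kebekus–Peternell–Taji and Zhang–Zhang–Zhang, and answers the functoriality question raised by the latter authors.

## 1. Introduction

### 1.1. Known results

On a compact Kähler manifold, local systems are equivalent to semistable Higgs bundles with vanishing Chern numbers. This is due to Hitchin, Donaldson, Corlette and Simpson [C, S1, S2]. The non-projective semistable case is in [NZ, De].

Greb, Kebekus, Peternell and Taji [GKPT] extended the correspondence to projective klt spaces. C. Zhang, S. Zhang and X. Zhang [ZZZ, Theorem 1.3] extended it to compact Kähler klt spaces, as a bijection compatible with resolutions. They left open whether it is functorial for arbitrary morphisms [ZZZ, end of §5.3.1]. For sheaves without Higgs field, Cao, Deng and Matsumura [CDM] proved a related flatness theorem on potentially klt Kähler spaces.

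For general proper varieties, Simpson [S3] describes local systems by simplicial Higgs bundles on a smooth hypercovering. This does not give vector bundles on the variety itself, or a numerical criterion there. To my knowledge, no such correspondence was known in arbitrary dimension beyond singularities of klt type, even for projective varieties.

### 1.2. New results

Complex spaces are reduced, and may be reducible. A space is *weakly normal* if every local continuous function that is holomorphic on the regular locus is holomorphic. Normal spaces and normal crossing spaces are examples.

Let $\check\Omega^1_X$ be the sheaf of Kähler differentials modulo those vanishing on $X_{\rm reg}$. A *Higgs bundle* on $X$ is a holomorphic vector bundle $E$ with a section $\theta$ of $\mathcal{E}nd\,E\otimes\check\Omega^1_X$ such that $\theta\wedge\theta=0$ on $X_{\rm reg}$.

Let $X$ be compact Kähler. Define $\mathrm{Higgs}(X)$ to be the category of Higgs bundles satisfying the following condition on each irreducible component $X_0$ of dimension $n\ge1$. For some Kähler classes $\omega_0,\dots,\omega_{n-2}$ on $X$, the Higgs bundle is slope semistable on $X_0$ with respect to $\omega_0\cdots\omega_{n-2}$, and
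$$c_1(E)\,\omega_0\cdots\omega_{n-2}\cdot[X_0]=0,\qquad \mathrm{ch}_2(E)\,\omega_1\cdots\omega_{n-2}\cdot[X_0]=0. \tag{1}$$
The second equation is omitted if $n=1$. Semistability is tested on a resolution, using the pulled-back classes. For normal $X$ this is the usual notion.

Let $\mathrm{Loc}(X)$ be the category of complex local systems of finite rank.

**Theorem A.** *For every weakly normal compact Kähler space $X$ there is an exact equivalence of tensor categories*
$$\mathbf V_X:\mathrm{Higgs}(X)\longrightarrow\mathrm{Loc}(X),$$
*equal to Simpson's when $X$ is smooth, with the following properties.*

1. *For every holomorphic map $f:Z\to X$ of such spaces, $f^*$ maps $\mathrm{Higgs}(X)$ to $\mathrm{Higgs}(Z)$, and $\mathbf V_Zf^*=f^*\mathbf V_X$ canonically.*
2. *$E$ and $\mathbf V_X(E,\theta)$ have the same underlying topological vector bundle. In particular $c_i(E)=0$ in $H^{2i}(X,\mathbb Q)$ for $i>0$. Semistability holds for every choice of Kähler classes.*
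3. *Near every point, $E$ has a holomorphic frame in which $\theta=dA$ for a matrix $A$ of holomorphic functions.*
4. *If $X$ is normal and connected, stable objects correspond to simple local systems, and polystable objects to semisimple ones. A polystable object has a continuous Hermitian metric on all of $X$ that is pluriharmonic on $X_{\rm reg}$. Its Chern curvature and $\theta$ are bounded with respect to any Kähler form on $X$.*

An arbitrary compact Kähler space is homeomorphic to its weak normalization. So Theorem A describes the local systems on every compact Kähler space.

The papers [GKPT, ZZZ] allow Higgs fields with values in the larger sheaf $\Omega^{[1]}_X=(\Omega^1_X)^{\vee\vee}$. For normal $X$, call the resulting category $\mathrm{Higgs}^{[1]}(X)$.

**Theorem B.** *If the compact Kähler space $X$ has rational singularities, then $\mathrm{Higgs}^{[1]}(X)=\mathrm{Higgs}(X)$.*

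Klt singularities are rational. Hence these theorems contain [ZZZ, Theorem 1.3], extend it with unchanged definitions to rational singularities, and prove its functoriality. Section 8 shows that Theorem A fails without weak normality, and that Theorem B fails for log canonical singularities.

There is also a consequence for regular loci.

**Corollary C.** *Let $X$ be any connected normal compact Kähler space. The following categories are equivalent:*

- *local systems on $X_{\rm reg}$ with finite monodromy near each point of $X$;*
- *Higgs bundles on $X_{\rm reg}$ whose pull-back to some finite Galois quasi-étale cover $Z\to X$ extends to an object of $\mathrm{Higgs}(Z)$.*

For klt $X$ these are the two categories of [ZZZ, Theorem 1.7], by [ZZZ, Theorem 1.12] and Theorem B. Outside the klt case I do not claim a description of the second category by Chern numbers of reflexive sheaves.

### 1.3. Method

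The proof in [ZZZ] uses orbifold modifications, maximally quasi-étale covers, and the simple connectedness and rational chain connectedness of the fibres of a resolution. None of these is available here, and our proofs use no result of [ZZZ].

*Ascent* (§§3–4) shows that objects of $\mathrm{Higgs}(X)$ pull back to semistable Higgs bundles with vanishing Chern numbers on a resolution. The argument is numerical. It adapts the elementary transformations in Bogomolov's restriction theorem [HL, §7.3] and the idea of varying the polarization, as in [L].

*Descent* (§§5–7) constructs holomorphic frames on $X$ by Birkhoff factorization of a family of flat frames. This device comes from the theory of harmonic maps [DPW]. It is related to Daniel's period map [Da], which [ZZZ] use in the semisimple case.

## 2. Conventions on Kähler spaces

A Kähler form on $X$ is given by local smooth strictly plurisubharmonic potentials whose differences are real parts of holomorphic functions. It has a class in $H^2(X,\mathbb R)$. Closed subspaces, products, blow-ups and finite covers of compact Kähler spaces are Kähler; see [V].

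A *resolution* $\pi:Y\to X$ will mean a Hironaka resolution. Thus $\pi$ is a composite of blow-ups, it is an isomorphism over $X_{\rm reg}$, and $\pi^{-1}(X_{\rm sing})$ is a simple normal crossing divisor. The manifold $Y$ is compact Kähler and may be disconnected. There is an effective divisor $\Delta$ supported on $\pi^{-1}(X_{\rm sing})$ with $-\Delta$ relatively ample. So for every Kähler class $\omega$ on $X$,
$$\pi^*\omega-t[\Delta]\ \text{ is Kähler for small }t>0. \tag{2}$$

Let $w:W\to X$ be a surjective holomorphic map from a compact manifold. It has local sections over a dense Zariski open subset of $X_{\rm reg}$. Together with Riemann's extension theorem, this gives:

**(W)** A local holomorphic form on $X_{\rm reg}$ with zero pull-back to $W$ is zero. If $X$ is weakly normal, a local continuous function on $X$ with holomorphic pull-back to $W$ is holomorphic.

Given a map $f:Z\to X$ of compact Kähler spaces, choose a resolution $Z'\to Z$, and let $W$ resolve $(Z'\times_XY)_{\rm red}$. We obtain maps
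$$w:W\to Z'\to Z,\qquad h:W\to Y,\qquad fw=\pi h,\qquad w\text{ surjective}. \tag{3}$$
A Kähler differential form that vanishes on $X_{\rm reg}$ pulls back to zero on $Y$, hence on $W$, hence on $Z_{\rm reg}$ by (W). Applying this in degrees 1 and 2 shows that Higgs bundles can be pulled back by every $f$, even if $f(Z)\subset X_{\rm sing}$.

## 3. Higgs sheaves and nef classes

Let $M$ be a connected compact Kähler manifold of dimension $n\ge2$, and let $\kappa$ be a Kähler class. Chern classes of coherent sheaves are taken in rational cohomology [AH]. We often omit the Higgs field from the notation.

A *polarization* is a pair $(\alpha,\Gamma)$, where $\alpha$ is a nef class, $\Gamma$ is a product of $n-2$ nef classes, and $\alpha^2\Gamma>0$. Degrees and slopes $\mu$ are taken with respect to $\alpha\Gamma$. Put $q(\xi)=\xi^2\Gamma$ for $\xi\in H^{1,1}(M,\mathbb R)$. We use four standard facts.

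**(F1) Hodge index.** The form $q$ has exactly one positive eigenvalue. For Kähler classes this is [DN], and the nef case follows by a limit. Hence $q(\xi)\le(\xi\alpha\Gamma)^2/q(\alpha)$. Also,
$$\|\xi\|_\alpha^2:=2(\xi\alpha\Gamma)^2/q(\alpha)-q(\xi)$$
defines a seminorm, and $|\xi\eta\Gamma|\le\|\xi\|_\alpha\|\eta\|_\alpha$.

**(F2) Modifications.** Let $\sigma:M'\to M$ be a bimeromorphic morphism of compact Kähler manifolds, and let $E$ be a torsion-free Higgs sheaf. The saturated Higgs subsheaves of $E$ and of $\sigma^*E/\mathrm{torsion}$ correspond bijectively. Their degrees agree for the pulled-back classes. One can make $\sigma^*E/\mathrm{torsion}$ locally free by blowing up over the non-locally-free locus of $E$.

**(F3) Boundedness.** For nef classes $\beta_i$, the numbers $c_1(F)\beta_1\cdots\beta_{n-1}$ with $F\subset E$ are bounded above. Indeed, we may assume that $E$ is locally free. For Kähler $\beta_i$, the Chern–Weil formula gives the bound $C\kappa\beta_1\cdots\beta_{n-1}$, where $C$ depends only on $E$ and $\kappa$. This bound passes to the limit.

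**(F4) Harder–Narasimhan filtrations exist.** Let $\mu^*$ be the supremum of the slopes of Higgs subsheaves, and let $k$ be the largest rank in which it is approached. If $F,F'$ are saturated of rank $k$ and slope $>\mu^*-\delta$, then
$$\deg(F+F')=\deg F+\deg F'-\deg(F\cap F')>\mu^*\operatorname{rk}(F+F')-2k\delta.$$
For small $\delta$ this forces $\operatorname{rk}(F+F')=k$, so $F=F'$. Thus a maximal destabilizing subsheaf exists.

The analytic input of this section is the following [CW, Theorem 3.2 and Corollary 3.4].

**(HE)** Suppose that all classes in the polarization are Kähler. A Higgs bundle is polystable if and only if it has a Hermitian–Einstein metric. In that case $2\,\mathrm{ch}_2(E)\Gamma\le q(c_1(E))/\operatorname{rk}E$. In particular, tensor products of stable Higgs bundles are polystable.

**Proposition 3.1.** *Let $E,F$ be semistable torsion-free Higgs sheaves for a polarization $(\alpha,\Gamma)$. Then:*

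(a) $2\,\mathrm{ch}_2(E)\Gamma\le q(c_1(E))/\operatorname{rk}E$;

(b) *$(E\otimes F)/\mathrm{torsion}$ is semistable.*

*Proof.* We use induction on $\operatorname{rk}E$ for (a), and on $\operatorname{rk}E+\operatorname{rk}F$ for (b), over all manifolds and polarizations.

We may assume that both sheaves are locally free. For (b) this is (F2). For (a), first replace $E$ by $E^{\vee\vee}$. This does not decrease $\mathrm{ch}_2\cdot\Gamma$, because $\mathrm{ch}_2(E^{\vee\vee}/E)$ is an effective cycle. The modification in (F2) is then an isomorphism outside a set $\Sigma\subset M$ of codimension at least 3. It changes neither side of (a), since $H^4(M)\to H^4(M\setminus\Sigma)$ is injective.

Add $\varepsilon\kappa$ to each class of the polarization, and mark the new data with a subscript $\varepsilon$. By (F3), every Higgs subsheaf of $E$ has $\mu_\varepsilon\le\mu(E)+C\varepsilon$. Also $\mu_\varepsilon(E)=\mu(E)+O(\varepsilon)$. So all Harder–Narasimhan slopes of $E$ for the new polarization are $\mu(E)+O(\varepsilon)$.

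Therefore either $E$ is $\varepsilon$-stable, or it has a filtration of length at least two whose quotients $G_i$ are torsion-free, $\varepsilon$-semistable, and of slope $\mu(E)+O(\varepsilon)$. The implied constants do not depend on $\varepsilon$.

(a) In the stable case apply (HE). Otherwise put $r_i=\operatorname{rk}G_i$, $\xi_i=c_1(G_i)/r_i$, $r=\operatorname{rk}E$ and $\xi=c_1(E)/r$. By induction and (F1),
$$2\,\mathrm{ch}_2(E)\Gamma_\varepsilon\le\sum r_iq_\varepsilon(\xi_i)=rq_\varepsilon(\xi)+\sum r_iq_\varepsilon(\xi_i-\xi)\le rq_\varepsilon(\xi)+O(\varepsilon^2).$$
Here we used $q_\varepsilon(\alpha_\varepsilon)\ge q(\alpha)>0$. Now let $\varepsilon\to0$.

(b) If both bundles are $\varepsilon$-stable, apply (HE). Otherwise filter both as above, using the trivial filtration for a stable one. Then $E\otimes F$ has a filtration whose quotients agree, outside codimension two, with the tensor products of the graded pieces. These are $\varepsilon$-semistable by induction. In either case every Higgs subsheaf of $E\otimes F$ has $\mu_\varepsilon\le\mu(E)+\mu(F)+O(\varepsilon)$. Let $\varepsilon\to0$. ∎

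Let $E$ be any torsion-free Higgs sheaf. Suppose its Harder–Narasimhan factors have ranks $r_i$, first Chern classes $r_i\xi_i$ and slopes $\mu_1>\mu_2>\cdots$. Proposition 3.1 and (F1) give
$$2\,\mathrm{ch}_2(E)\Gamma\le\sum r_iq(\xi_i)\le\frac1{q(\alpha)}\sum r_i\mu_i^2. \tag{4}$$

Call a Higgs bundle $E$ **$\Gamma$-null** if $\mathrm{ch}_2(E)\Gamma=0$ and $E$ is semistable of degree zero for some polarization $(\alpha,\Gamma)$.

**Lemma 3.2 (change of polarization).** *If $E$ is $\Gamma$-null, then $c_1(E)\eta\Gamma=0$ for all $\eta\in H^{1,1}(M,\mathbb R)$, and $E$ is semistable with respect to $\beta\Gamma$ for every nef class $\beta$.*

*Proof.* Proposition 3.1 gives $q(c_1(E))\ge0$. Since the degree is zero, $\|c_1(E)\|_\alpha=0$. This proves the first claim.

For $t\ge0$ put $\alpha_t=\alpha+t\beta$, so that $q(\alpha_t)\ge q(\alpha)$. Let $m(t)\ge0$ be the maximal slope of a Higgs subsheaf with respect to $\alpha_t\Gamma$. Then $m(0)=0$.

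Consider the Harder–Narasimhan factors at time $t$, and put $r=\operatorname{rk}E$. Since $\sum r_i\mu_i=0$, we have $|\mu_i|\le r\,m(t)$. By (4), $\sum r_iq(\xi_i)\ge0$. Hence
$$\|\xi_1\|^2_{\alpha_t}\le\sum r_i\|\xi_i\|_{\alpha_t}^2\le 2r^3m(t)^2/q(\alpha).$$
Fix $T>0$. By (F1) there is $C_T>0$ such that $|\xi_1\beta\Gamma|\le C_Tm(t)$ for all $t\in[0,T]$. Evaluating the same subsheaf at time $s\ge0$ gives
$$m(s)\ge\xi_1\alpha_s\Gamma\ge(1-C_T|t-s|)\,m(t).$$
So $m(s)=0$ implies $m(t)=0$ whenever $t\in[0,T]$ and $|t-s|<1/C_T$. It follows that $m\equiv0$.

Thus $c_1(F)(\alpha+t\beta)\Gamma\le0$ for every Higgs subsheaf $F$ and every $t\ge0$. Divide by $t$ and let $t\to\infty$. ∎

**Lemma 3.3 (restriction).** *Let $E$ be $\Gamma$-null, and let $i:S\hookrightarrow M$ be any smooth connected hypersurface. Then the Higgs bundle $i^*E$ is semistable of degree zero with respect to $\Gamma|_S$.*

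*Proof.* The degree is zero by Lemma 3.2. Let $Q$ be a nonzero torsion-free Higgs quotient of $i^*E$, and let $\nu$ be its slope with respect to $\Gamma|_S$. We must show that $\nu\ge0$. Fix a polarization $(\alpha,\Gamma)$.

*Step 1.* Assume first that the kernel of $E|_S\to Q$ is invariant under the full field $E|_S\to E|_S\otimes\Omega^1_M|_S$, including its conormal component.

Let $Q_m=Q^{\otimes m}/\mathrm{torsion}$, a sheaf of rank $s_m$ on $S$. By the assumption,
$$E_m=\ker(E^{\otimes m}\to i_*Q_m)$$
is a Higgs sheaf on $M$. We have $E^{\otimes m}(-S)\subset E_m\subset E^{\otimes m}$, and $E^{\otimes m}$ is semistable of degree zero by Proposition 3.1. So the Harder–Narasimhan slopes of $E_m$ lie in $[-d,0]$, where $d=[S]\alpha\Gamma\ge0$. Since $\deg E_m=-s_md$, we get $\sum r_i\mu_i^2\le s_md^2$.

We have $\mathrm{ch}_2(E^{\otimes m})\Gamma=0$, because $\mathrm{ch}_2(E)\Gamma=c_1(E)^2\Gamma=0$. Riemann–Roch for the embedding $i$ [AH] therefore gives
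$$2\,\mathrm{ch}_2(E_m)\Gamma=s_m\big(q([S])-2m\nu\big).$$
By (4), $q([S])-2m\nu\le d^2/q(\alpha)$ for all $m\ge1$. Hence $\nu\ge0$.

*Step 2.* We reduce the general case to Step 1 by passing to a manifold of dimension $n+1$.

Blow up $S\times\{0\}$ in $M\times\mathbb P^1$. The preimage of $S$ then consists of two smooth divisors meeting transversally along a copy of $S$. Blow up this copy. Call the resulting Kähler manifold $N$, its projection $p:N\to M$, and the last exceptional divisor $P$. Then $\rho=p|_P:P\to S$ is a $\mathbb P^1$-bundle, and $P$ has multiplicity two in $p^*S$.

If $z$ is a local equation of $S$, it follows that $p^*dz$ vanishes as a section of $\Omega^1_N|_P$. So the conormal component of $\theta$ disappears along $P$. The quotient $\rho^*Q$ of $(p^*E)|_P$ therefore satisfies the assumption of Step 1.

It remains to find a product for which $p^*E$ is null. We omit $p^*$ on cohomology classes. Let $\varphi$ be the fibre class of $N\to\mathbb P^1$, and let $F\subset p^*E$ be a saturated Higgs subsheaf.

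- Restricting to a general $M\times\{t\}$ gives $c_1(F)\varphi\alpha\Gamma\le0$.
- Restricting to a general $\{y\}\times\mathbb P^1$, where $p^*E$ is trivial, gives $c_1(F)\alpha^2\Gamma\le0$.

Both numbers vanish for $F=p^*E$. Moreover $(\varphi+\alpha)^2\alpha\Gamma=2q(\alpha)>0$, and $\mathrm{ch}_2(p^*E)\alpha\Gamma=0$ for degree reasons. So $p^*E$ is $\alpha\Gamma$-null.

Let $\beta$ be a Kähler class on $N$. By Lemma 3.2, $p^*E$ is semistable of degree zero with respect to $\beta\alpha\Gamma$. The class $p_*\beta\in H^0(M,\mathbb R)$ is a positive number. So $\alpha^2\beta\Gamma>0$ and $\mathrm{ch}_2(p^*E)\beta\Gamma=0$. Hence $p^*E$ is $\beta\Gamma$-null.

Step 1, applied to $P\subset N$, now shows that $\rho^*Q$ has nonnegative slope with respect to $(\beta\Gamma)|_P$. This slope is $(\beta\cdot\ell)\,\nu$, where $\ell$ is a fibre of $\rho$. So $\nu\ge0$. ∎

## 4. Ascent

**Theorem 4.1.** *Let $X$ be a compact Kähler space. Let $\pi:Y\to X$ be the restriction of a resolution to one connected component, of dimension $n\ge2$. Put $a_i=\pi^*\omega_i$ for Kähler classes $\omega_0,\dots,\omega_{n-2}$ on $X$.*

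*Let $E$ be a Higgs bundle on $Y$ with $\mathrm{ch}_2(E)\in\pi^*H^4(X,\mathbb R)$. Suppose that $E$ is semistable of degree zero with respect to $a_0\cdots a_{n-2}$, and that $\mathrm{ch}_2(E)a_1\cdots a_{n-2}=0$.*

*Then for every Kähler class $\kappa$ on $Y$, the Higgs bundle $E$ is $\kappa$-semistable and $c_1(E)\kappa^{n-1}=\mathrm{ch}_2(E)\kappa^{n-2}=0$.*

*Proof.* The classes $a_i$ are represented by semipositive forms that are positive on a dense open set. Put $\Gamma_k=a_1\cdots a_k\kappa^{n-2-k}$. By hypothesis $E$ is $\Gamma_{n-2}$-null. By Lemma 3.2 it suffices to show that $E$ is $\Gamma_0$-null.

Suppose that $E$ is $\Gamma_k$-null for some $k\ge1$. Write
$$\Lambda=a_1\cdots a_{k-1}\kappa^{n-2-k},\qquad \Gamma_k=a_k\Lambda,\qquad\Gamma_{k-1}=\kappa\Lambda .$$

Let $\beta$ be any Kähler class on $Y$. By Lemma 3.2, $E$ is semistable of degree zero with respect to $\beta a_k\Lambda$, that is, for the polarization $(a_k,\beta\Lambda)$. So (4) gives
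$$\mathrm{ch}_2(E)\,\beta\,\Lambda\le0. \tag{5}$$

Next let $S\subset Y$ be a smooth connected hypersurface. We claim that
$$\mathrm{ch}_2(E)\,[S]\,\Lambda\le0. \tag{6}$$
If $\dim\pi(S)\le k$, the number is zero. Indeed, the restriction of $\mathrm{ch}_2(E)a_1\cdots a_{k-1}$ to $S$ comes from $H^{2k+2}(\pi(S),\mathbb R)=0$.

If $\dim\pi(S)\ge k+1$, then $a_k^2\Lambda[S]>0$, since this product has only $k+1$ factors pulled back from $X$. So $(a_k|_S,\Lambda|_S)$ is a polarization on $S$. By Lemma 3.3, $E|_S$ is semistable of degree zero for it. Applying (4) on $S$ gives (6).

By (2) we can write
$$a_k=\varepsilon\kappa+\kappa'+\sum b_j[S_j],$$
where $\varepsilon>0$, the class $\kappa'$ is Kähler, $b_j\ge0$, and the $S_j$ are smooth hypersurfaces. Multiply by $\mathrm{ch}_2(E)\Lambda$. The left side becomes zero, and every term on the right is nonpositive by (5) and (6). Hence $\mathrm{ch}_2(E)\kappa\Lambda=0$.

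We saw above that $E$ is semistable of degree zero for $(a_k,\kappa\Lambda)$. So $E$ is $\Gamma_{k-1}$-null, and descending induction finishes the proof. ∎

## 5. The correspondence on manifolds

We need Simpson's correspondence in a form that keeps the underlying smooth bundle fixed. The construction follows [S2, §3]; see also [De].

Let $M$ be a compact Kähler manifold. We treat its components separately. A *harmonic bundle* is a Hermitian Higgs bundle for which $D_0=D_0'+D_0''$ is flat, where $D_0''=\bar\partial+\theta$ and $D_0'=\partial+\theta^*$. Its metric is called pluriharmonic. Let $\mathcal H(M)$ be the category of Higgs bundles having a filtration by Higgs subbundles whose quotients admit pluriharmonic metrics. We use the following results.

- **(H1)** Every semisimple flat bundle underlies a harmonic bundle [C], [S2, Theorem 1].
- **(H2)** A Higgs bundle lies in $\mathcal H(M)$ if and only if it is $\kappa$-semistable with $c_1\kappa^{n-1}=\mathrm{ch}_2\kappa^{n-2}=0$ [NZ, Theorem 1.1].
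- **(H3)** For a harmonic bundle $H$, the inclusions of $(\ker D_0',D_0'')$ into $(A^\bullet(H),D_0)$ and into $(A^\bullet(H),D_0'')$ are quasi-isomorphisms [S2, Lemma 2.2].
- **(H4)** A saturated Higgs subsheaf $F$ of a harmonic bundle has nonpositive degree with respect to any product of $n-1$ closed semipositive $(1,1)$-forms. If the degree is zero, then $F$ is preserved by $D_0$ on the open set where it is a subbundle and all these forms are positive.

Statement (H4) is the Chern–Weil formula [S1, Lemma 3.2], applied on a modification where $F$ becomes a subbundle.

**Definition.** A *Simpson structure* on a smooth bundle $H$ is a pair of operators $(D',D'')$ satisfying
$$(D')^2=(D'')^2=D'D''+D''D'=0 \tag{7}$$
and having the following form. The bundle $H$ is a finite direct sum of harmonic bundles $H_j$, $j\in\mathbb Z$. We have $D'=D_0'$ and $D''=D_0''+A$, where the endomorphism-valued 1-form $A$ maps $H_j$ into $\bigoplus_{i<j}H_i$. The decomposition and the metrics are not part of the data.

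Simpson structures are preserved by sums, duals, tensor products and holomorphic pull-back. Each gives a flat bundle $(H,D=D'+D'')$ and a Higgs bundle $(H,D'')\in\mathcal H(M)$.

Write $D''=\bar\partial_H+\theta$ and $D'=\partial_H+\psi$, where $\theta$ has type $(1,0)$ and $\psi$ has type $(0,1)$. Splitting (7) by type shows that
$$D_\lambda=\partial_H+\bar\partial_H+\lambda^{-1}\theta+\lambda\psi\quad\text{is flat for all }\lambda\in\mathbb C^*. \tag{8}$$

**Proposition 5.1.** *Every flat bundle on $M$, and every object of $\mathcal H(M)$, comes from a unique Simpson structure on its underlying smooth bundle. A smooth bundle map between Simpson structures commutes with $D$ if and only if it commutes with $D''$.*

*Proof.* Let $\mathbf d$ denote $D$ or $D''$. For any Simpson structure, the inclusion
$$(\ker D',D'')\hookrightarrow(A^\bullet(H),\mathbf d) \tag{9}$$
is a quasi-isomorphism. To see this, filter both sides using the subbundles $\bigoplus_{j\le k}H_j$. Since $D'$ preserves each $H_j$, the maps on graded pieces are those of (H3).

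Apply (9) in degree zero to a Hom bundle. It shows that a map commuting with $\mathbf d$ commutes with both $D'$ and $D''$. This proves the last assertion. Applied to the identity map, it also proves uniqueness.

For existence, by (H1) and the definition of $\mathcal H(M)$, it suffices to treat an extension $0\to K\to H\to L\to0$ in which $K$ and $L$ already have Simpson structures. In a smooth splitting,
$$\mathbf d=\begin{pmatrix}\mathbf d_K&\eta\\0&\mathbf d_L\end{pmatrix},\qquad \mathbf d\eta=0.$$
Changing the splitting changes $\eta$ by an arbitrary $\mathbf d$-exact form. By (9) we can arrange that $D'\eta=D''\eta=0$. Then
$$D'=\begin{pmatrix}D'_K&0\\0&D'_L\end{pmatrix},\qquad D''=\begin{pmatrix}D''_K&\eta\\0&D''_L\end{pmatrix}$$
is the required structure, once the indices of $L$ are shifted above those of $K$. ∎

**Corollary 5.2.** *Let $\pi:Y\to X$ be a resolution of a compact Kähler space. A Higgs bundle on $X$ lies in $\mathrm{Higgs}(X)$ if and only if its pull-back lies in $\mathcal H(Y)$. In that case it is semistable and satisfies (1) for all Kähler classes on $X$.*

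*Proof.* Theorem 4.1 and (H2) give one direction; on components of dimension at most one, Theorem 4.1 is not needed. Conversely, objects of $\mathcal H(Y)$ have vanishing real Chern classes. By (H4) they are iterated extensions of Higgs bundles that are semistable of degree zero for the pulled-back classes. ∎

## 6. A descent lemma

Fix a resolution $\pi:Y\to X$ of a compact Kähler space. Let $U\subset X$ be open.

Call a vector-valued form $B$ on $\pi^{-1}(U)$ **basic** if $a^*B=b^*B$ over $U$ whenever $a,b:M\to Y$ are holomorphic maps from a compact Kähler manifold with $\pi a=\pi b$. The same definition applies to forms with values in a holomorphic bundle pulled back from $X$. Pull-backs of sections of $\check\Omega^1_X$ are basic.

**Lemma 6.1.** *Let $\mathcal A$ be a unital complex Banach algebra. Let $B$ be a basic smooth $\mathcal A$-valued 1-form on $\pi^{-1}(U)$ with $dB+B\wedge B=0$. Then every $x\in U$ has a neighbourhood $U'$ with a continuous map $g:U'\to\mathcal A^\times$ such that $g(x)=1$, the map $\tilde g=g\circ\pi$ is smooth, and*
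$$d\tilde g+B\tilde g=0. \tag{10}$$

*Proof.* By flatness, (10) has a unique germ of a solution with any prescribed invertible value at any given point. Let $\mathcal S$ be the sheaf of invertible solutions, and put $F=\pi^{-1}(x)$.

Let $a:M\to F$ be a resolution of the reduced fibre. Comparing $a$ with a constant map into $F$ gives $a^*B=0$. So local solutions have locally constant pull-back to $M$. Since $a$ is proper and surjective, they are locally constant on $F$.

It follows that the germs taking the value 1 at the points of $F$ form a section of $\mathcal S|_F$. A section of a sheaf over a compact subset of a manifold extends to a neighbourhood. Since $\pi$ is proper, we obtain a solution $\tilde g$ on some $\pi^{-1}(U')$ with $\tilde g|_F=1$.

Now let $R$ be a resolution of $(Y\times_XY)_{\rm red}$, with projections $a,b:R\to Y$. Over $U'$, the functions $\tilde g\circ a$ and $\tilde g\circ b$ solve the same equation, because $B$ is basic. So the set where they agree is open. It contains the whole fibre of $R\to X$ over $x$. By properness, they agree everywhere over $U'$ after we shrink $U'$.

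Thus $\tilde g$ is constant on each fibre of $\pi$, whether or not the fibre is connected. Since $\pi$ is a closed surjection, $\tilde g$ descends to a continuous map $g$. ∎

## 7. Proofs of the main results

Let $X$ be a weakly normal compact Kähler space, with resolution $\pi:Y\to X$.

### 7.1. From local systems to Higgs bundles

Let $V\in\mathrm{Loc}(X)$, and let $H$ be the associated topological vector bundle on $X$. The flat bundle $\pi^*H$ has a unique Simpson structure, with components $\partial_H,\bar\partial_H,\theta_Y,\psi$.

Define $E$ to be the sheaf of continuous sections of $H$ whose pull-back to $Y$ is $\bar\partial_H$-holomorphic.

**Proposition 7.1.** *The sheaf $E$ is locally free, with underlying topological bundle $H$, and $\pi^*E=(\pi^*H,\bar\partial_H)$. Near each point it has a frame in which $\theta_Y=\pi^*dA$, for a matrix $A$ of holomorphic functions on $X$.*

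*Proof.* Trivialize $V\cong\mathbb C^r$ on a neighbourhood $U$ of $x$. Then $\theta_Y$ and $\psi$ are matrices of 1-forms on $\pi^{-1}(U)$, and
$$D=d,\qquad\bar\partial_H=\bar\partial-\psi.$$
Both matrices are basic. Indeed, if $a,b:M\to Y$ satisfy $\pi a=\pi b$, the two pulled-back Simpson structures have the same flat bundle. So they coincide by Proposition 5.1.

Let $\mathcal A$ be the Banach algebra of series $\sum_{k\in\mathbb Z}c_k\lambda^k$ with $c_k\in M_r(\mathbb C)$ and $\sum\|c_k\|<\infty$. It is the direct sum of two closed subalgebras: $\mathcal A_+$, with powers $k\ge0$, and $\mathcal A_-$, with powers $k<0$. The form
$$B=(\lambda^{-1}-1)\theta_Y+(\lambda-1)\psi$$
is basic, and $d+B=D_\lambda$ is flat by (8). Lemma 6.1 gives a map $g$ into $\mathcal A^\times$ near $x$, with $g(x)=1$.

By the inverse function theorem, multiplication $\mathcal A_+\times(1+\mathcal A_-)\to\mathcal A$ is biholomorphic near $(1,1)$. After shrinking $U$, we can therefore write
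$$g=uv,\qquad u^{\pm1}\in\mathcal A_+,\qquad v^{\pm1}\in1+\mathcal A_-.$$
The factors are continuous on $U$ and have smooth pull-backs, which we denote by the same letters. Write $u=u_0+u_1\lambda+\cdots$ and $v=1+v_{-1}\lambda^{-1}+\cdots$. The matrix $u_0$ is invertible. Equation (10) becomes
$$u^{-1}du+u^{-1}Bu=-dv\,v^{-1}. \tag{11}$$

The $(0,1)$-part of the left side takes values in $\mathcal A_+$. The right side takes values in $\mathcal A_-$. So the $(0,1)$-parts of both sides vanish. This gives
$$\bar\partial v=0,\qquad \bar\partial u_0-\psi u_0=0.$$
The columns of $u_0$ thus form a continuous frame of $H|_U$ whose pull-back is a $\bar\partial_H$-holomorphic frame. By (W), they are a basis of $E|_U$ over $\mathcal O_U$.

The entries of $v_{-1}$ are continuous on $U$ and holomorphic on $\pi^{-1}(U)$. By (W) they are holomorphic on $U$. The coefficient of $\lambda^{-1}$ in (11) reads
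$$u_0^{-1}\theta_Yu_0=-dv_{-1}.$$
So we may take $A=-v_{-1}$. ∎

The local fields $dA$ agree on $X_{\rm reg}$, where they all represent $\theta_Y$. So they glue to a Higgs field $\theta$ with values in $\check\Omega^1_X$, and $\pi^*\theta=\theta_Y$. By Corollary 5.2,
$$\mathbf E_X(V):=(E,\theta)\in\mathrm{Higgs}(X).$$

### 7.2. From Higgs bundles to local systems

Consider a pair $(E,\theta_Y)$ with the following property:

$(*)$ $E$ is a holomorphic vector bundle on $X$, $\theta_Y$ is a basic Higgs field on $\pi^*E$, and $(\pi^*E,\theta_Y)\in\mathcal H(Y)$.

By Corollary 5.2, every object of $\mathrm{Higgs}(X)$ gives such a pair.

Let $D$ be the flat connection of the Simpson structure on $\pi^*E$. In a local holomorphic frame of $E$, write $D=d+B$. If $a,b:M\to Y$ satisfy $\pi a=\pi b$, the two pulled-back Higgs bundles coincide. By Proposition 5.1, so do their flat connections. Hence $B$ is basic.

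Lemma 6.1, with $\mathcal A=M_r(\mathbb C)$, gives local continuous frames of $E$ whose pull-backs are flat. Let $V$ be the sheaf of continuous sections of $E$ with flat pull-back. A function on $X$ with locally constant pull-back is locally constant, since $\pi$ is proper and surjective. So $V$ is a local system, with these frames as local bases. For $(E,\theta)\in\mathrm{Higgs}(X)$ we put $\mathbf V_X(E,\theta)=V$.

### 7.3. Proof of Theorem A

Both constructions preserve the topological bundle on $X$ and the Simpson structure on its pull-back. From these data one recovers $V$ as the continuous sections with flat pull-back. By (W), one recovers $E$ as the continuous sections with holomorphic pull-back. The field $\theta$ is determined by its restriction to $X_{\rm reg}$. So $\mathbf V_X$ and $\mathbf E_X$ are mutually inverse on objects.

For the same reasons, and by Proposition 5.1, the morphisms in both categories are exactly the continuous bundle maps whose pull-back is smooth and commutes with $D'$ and $D''$. So $\mathbf V_X$ is an equivalence. It is exact because it preserves fibres. It respects tensor products and duals because Simpson structures do. For smooth $X$ it is the correspondence of Section 5.

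**Property 1.** Let $f:Z\to X$ be holomorphic, and let $V\in\mathrm{Loc}(X)$. The Higgs bundles $\mathbf E_Z(f^*V)$ and $f^*\mathbf E_X(V)$ have the same underlying topological bundle.

Pull both back to the manifold $W$ of (3). Each pull-back comes from a Simpson structure on the flat bundle of $w^*f^*V=h^*\pi^*V$. By uniqueness they are equal. By (W), the identity of the topological bundle on $Z$ is holomorphic and respects the Higgs fields. Thus
$$\mathbf E_Z(f^*V)=f^*\mathbf E_X(V).$$
These identifications are identities on the underlying bundles, so they are compatible with composition. Taking $f=\mathrm{id}$ shows that the functors do not depend on the resolution.

**Properties 2 and 3.** These follow from the construction, Corollary 5.2 and Proposition 7.1. For the Chern classes, note that $X$ is a finite polyhedron, and flat bundles on a finite polyhedron have vanishing rational Chern classes.

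**Property 4.** Let $X$ be normal and connected, and let $(E,\theta)=\mathbf E_X(V)$. A nonzero proper local subsystem of $V$ gives a nonzero proper Higgs subbundle of degree zero. So stability of $E$ implies simplicity of $V$.

Conversely, suppose that $V$ is simple. By normality, $\pi_1(X^\circ)\to\pi_1(X)$ is surjective for every dense Zariski open set $X^\circ$. So each $V|_{X^\circ}$ is simple, and so is $\pi^*V$. By (H1) and uniqueness, the Simpson structure is that of a harmonic bundle. By (H4), a nonzero proper saturated Higgs subsheaf of degree zero would give a nonzero proper local subsystem on some $X^\circ$. Hence $E$ is stable.

The equivalence preserves idempotent endomorphisms, and therefore direct sum decompositions. So polystable objects correspond to semisimple ones.

For semisimple $V$, choose a pluriharmonic metric on $\pi^*V$, and write it as a matrix in a local trivialization of $V$. The connection $d-\theta_Y-\psi$ is unitary. The basic forms $\theta_Y$ and $\psi$ vanish on a resolution of each fibre of $\pi$. The fibres are connected, so the matrix is constant on them. The metric therefore descends to a continuous Hermitian metric on $X$.

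Since $\theta=dA$ locally, $\theta$ is bounded with respect to any Kähler form on $X$. So is the Chern curvature, which equals $-[\theta,\theta^*]$. ∎

### 7.4. Proof of Theorem B

Kebekus and Schnell [KS, Theorem 1.11] construct pull-back maps for reflexive differentials along all holomorphic maps between spaces with rational singularities. These maps satisfy the composition law and agree with the usual pull-back wherever that is defined.

Let $(E,\theta)\in\mathrm{Higgs}^{[1]}(X)$. Then $\theta$ pulls back to a holomorphic Higgs field $\theta_Y$ on $\pi^*E$. It is basic by the composition law. By Theorem 4.1 and (H2), the pair $(E,\theta_Y)$ satisfies $(*)$.

Section 7.2 gives a local system $V$ with the same Simpson structure on $Y$. By (W), the vector bundle of $\mathbf E_X(V)$ is $E$. Its Higgs field agrees with $\theta$ on $X_{\rm reg}$. So $\theta$ takes values in $\check\Omega^1_X\subset\Omega^{[1]}_X$, and $(E,\theta)\in\mathrm{Higgs}(X)$. The reverse inclusion is clear. ∎

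### 7.5. Proof of Corollary C

By Grauert–Remmert, each finite Galois étale cover $Z^\circ\to X_{\rm reg}$ extends to a normal finite cover $Z\to X$. The space $Z$ is Kähler. Let $G$ be the Galois group.

Since $Z$ is normal and $Z\setminus Z^\circ$ has codimension at least two, restriction to $Z^\circ$ is fully faithful for both local systems and Higgs bundles. So $G$-equivariant objects on $Z$ are the same as objects on $X_{\rm reg}$ whose pull-back extends to $Z$.

By Theorem A(1), the two categories of $G$-equivariant objects are equivalent, compatibly with passing to larger covers. Take the union over all pointed Galois covers. It remains to identify the local systems $V$ on $X_{\rm reg}$ that extend on some cover.

If $V$ extends on a cover, then near each point of $X$ it is trivialized by a finite cover. So its local monodromy is finite.

Conversely, suppose that the local monodromy groups are finite. The group $\pi_1(X_{\rm reg})$ is finitely generated. By Selberg's lemma, there is a finite Galois cover on which the monodromy group of $V$ is torsion-free. The local monodromy groups on this cover are finite and torsion-free, hence trivial. Since $Z$ is normal, the local system extends to $Z$. ∎

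## 8. Examples

**Weak normality is needed in Theorem A.** The cuspidal plane cubic is simply connected, but its $\mathrm{Pic}^0$ is $\mathbb C$. So $\mathrm{Higgs}(X)$ has infinitely many isomorphism classes of rank one, whereas $\mathrm{Loc}(X)$ has one.

**Theorem B fails for log canonical singularities.** Let $X\subset\mathbb P^3$ be the cone over a smooth plane cubic $C$. It is log canonical and simply connected. A nonzero holomorphic 1-form on $C$ pulls back to a section $\eta$ of $\Omega_X^{[1]}$. The objects $(\mathcal O_X,c\eta)$, $c\in\mathbb C$, of $\mathrm{Higgs}^{[1]}(X)$ are pairwise non-isomorphic. So the correspondence with reflexive Higgs fields is false here, while Theorem A holds.

**Not every Higgs bundle on a resolution descends.** Let $X$ be the projective cone over a fake projective plane $S$, for a sufficiently ample line bundle $L$. Since $H^i(S,L^k)=0$ for $i>0$ and $k\ge0$, the vertex is a rational singularity. The cone is simply connected. Its resolution $Y$ is a $\mathbb P^1$-bundle over $S$, so $\pi_1(Y)$ is an infinite linear group. Hence $\pi^*:\mathrm{Higgs}(X)\to\mathrm{Higgs}(Y)$ is not essentially surjective. The descent theorem [ZZZ, Theorem 1.15] therefore does not extend to rational singularities, although the correspondence itself does.

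## References

- [AH] M. Atiyah, F. Hirzebruch, *Analytic cycles on complex manifolds* and *The Riemann–Roch theorem for analytic embeddings*, Topology 1 (1962).
- [C] K. Corlette, *Flat G-bundles with canonical metrics*, J. Differential Geom. 28 (1988).
- [CDM] J. Cao, Y. Deng, S. Matsumura, *A flatness criterion for pseudo-effective sheaves on compact Kähler spaces*, arXiv:2609.05154.
- [CW] X. Chen, R. Wentworth, *The nonabelian Hodge correspondence for balanced Hermitian metrics of Hodge–Riemann type*, Math. Res. Lett. 31 (2024); arXiv:2106.09133.
- [Da] J. Daniel, *Loop Hodge structures and harmonic bundles*, Algebr. Geom. 4 (2017).
- [De] Y. Deng, *A note on the Simpson correspondence for semistable Higgs bundles*, Pure Appl. Math. Q. 17 (2021).
- [DN] T.-C. Dinh, V.-A. Nguyên, *The mixed Hodge–Riemann bilinear relations for compact Kähler manifolds*, Geom. Funct. Anal. 16 (2006).
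- [DPW] J. Dorfmeister, F. Pedit, H. Wu, *Weierstrass type representation of harmonic maps into symmetric spaces*, Comm. Anal. Geom. 6 (1998).
- [GKPT] D. Greb, S. Kebekus, T. Peternell, B. Taji, *Nonabelian Hodge theory for klt spaces and descent theorems for vector bundles*, Compos. Math. 155 (2019).
- [HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge University Press, 2010.
- [KS] S. Kebekus, C. Schnell, *Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities*, J. Amer. Math. Soc. 34 (2021); arXiv:1811.03644.
- [L] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).
- [NZ] Y. Nie, X. Zhang, *A note on semistable Higgs bundles over compact Kähler manifolds*, Ann. Global Anal. Geom. 48 (2015); arXiv:1506.02146.
- [S1] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).
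- [S2] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).
- [S3] C. Simpson, *Local systems on proper algebraic V-manifolds*, arXiv:1010.3363.
- [V] J. Varouchas, *Kähler spaces and proper open morphisms*, Math. Ann. 283 (1989).
- [ZZZ] C. Zhang, S. Zhang, X. Zhang, *Non-abelian Hodge correspondence over singular Kähler spaces*, arXiv:2601.13071.

Where an arXiv number is given, theorem numbers refer to the arXiv version.
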